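\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\CP{\mathbb{CP}}
\def\J{\mathcal J}
\def\U{{\rm U}}
\def\d{{\rm d}}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\supp{\mathop{\rm supp}}
\def\area{\mathop{\rm area}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\epsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\si{\sigma}
\def\ze{\zeta}
\def\vp{\varphi}
\def\om{\omega}
\def\Om{\Omega}
\def\De{\Delta}
\def\La{\Lambda}
\def\Si{\Sigma}
\def\pd{\partial}
\def\na{\nabla}
\def\w{\wedge}
\def\sm{\setminus}
\def\ti{\tilde}
\def\ov{\overline}
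\begin{document}
\title{The count of special Lagrangian homology\\ 3-spheres depends on the K\"ahler class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s1}

An {\it almost Calabi--Yau $3$-fold\/} $(M,J,\om,\Om)$ is a compact complex 3-fold with a K\"ahler form $\om$ and a holomorphic volume form $\Om$. A {\it special Lagrangian $3$-fold\/} ({\it SL $3$-fold\/}) in $M$ is a real 3-submanifold on which $\om$ and $\Im(e^{-i\vartheta}\Om)$ vanish, for a constant $\vartheta$. An SL 3-fold which is a rational homology sphere is rigid, and survives every small change of $(J,\om,\Om)$.

Joyce \cite{Joyc1} proposed to count these homology spheres. For $\de\in H_3(M,\Z)$ he defined $I(\de)$ as a sum over the SL homology 3-spheres $N$ in the class $\de$, immersed ones included, with weight $|H_1(N,\Z)|$. He conjectured that for generic structures $I(\de)$ is {\it independent of the K\"ahler class}. One purpose of his papers on conical singularities was to supply the analysis for this. The theorems of \cite{Joyc4} on desingularization in families are used in \cite{Joyc5} to show that, as $[\om]$ varies, one SL homology sphere can pass through a $T^2$-cone singularity and become two, and that $I$ is conserved when it does. It remained to decide whether any other degeneration can change~$I$.

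We shall show that the conjecture is false, even for Ricci-flat metrics. Our main result, Theorem \ref{main}, gives a simply connected projective Calabi--Yau 3-fold $(M,J,\Om)$, a primitive class $\de$, and two Ricci-flat K\"ahler forms $\om_\pm$ on $(M,J)$, such that {\it for $\om_+$ the class $\de$ contains an immersed special Lagrangian $3$-sphere, while for $\om_-$ it contains no special Lagrangian integral cycle at all}. Both statements hold on open sets of almost Calabi--Yau structures, so genericity does not help. Hence no count with nonnegative weights that sees immersed spheres is invariant, whichever singular objects it includes. We also determine which singular homology spheres can occur near $\om_+$, so that the weights left undefined in \cite{Joyc1} play no part.

The idea is as follows. We take $M$ to be the resolution of $(K\times E)/\Z_2$, where $E$ is an elliptic curve and $K$ is a K3 surface close to having an $A_3$ singularity, and we vary the area of $E$ by a factor $s$. Small SL cycles are modelled on SL cycles in $Y\times E$, for $Y$ a Gibbons--Hawking space with four centres. Three centres are the vertices of a triangle, and the fourth, $p_*$, lies inside it. We prove that {\it every} $\Z_2$-invariant SL cycle in a certain class comes from an obstacle problem for the real Monge--Amp\`ere equation on the triangle. The three arcs of the free boundary give the circles in which the cycle meets the fixed locus of~$\Z_2$.

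When $s$ is large, there is a solution with one arc caught on $p_*$. Its circle is then broken into two. Each circle can be desingularized in $M$ in two ways, and we treat these two circles in opposite ways. The resulting sphere has nonzero intersection number with a 3-cycle lying over a loop that separates $p_*$ from the ends of the arc. When $s$ is small the free boundary cannot reach this loop, and so no SL cycle can represent the same class.

Section \ref{s2} gives background and states the conjecture. Sections \ref{s3} and \ref{s4} study the model $Y\times E$. We pass to $K\times E$ in \S\ref{s5} and to $M$ in \S\ref{s6}, and prove the main result in~\S\ref{s7}.

We use several ideas of other authors. The reduction of $\U(1)$-invariant SL 3-folds to surfaces, and their study by counting intersections, are due to Joyce \cite{Joyc2}. Habibi Esfahani and Li \cite{EsLi} constructed SL 3-folds in $Y\times\C$ from a Dirichlet problem for the same Monge--Amp\`ere equation, with centres in convex position, and we follow them in proving smoothness using tangent cones. Moment maps are used to force symmetry in \cite{BEL,Imag}. The obstacle problem for the Monge--Amp\`ere equation was studied by Savin \cite{Savi}. Our local models in \S\ref{s62} have nonzero symplectic flux, so that the gluing there is an analogue, along circles, of the case $Y(L)\ne0$ of \cite[\S6]{Joyc4}. Propositions \ref{k3} and \ref{metric} on Ricci-flat metrics are of known types, and are proved only to have them in the form we need.

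\section{Special Lagrangian geometry}
\label{s2}

\subsection{SL 3-folds and SL cycles}

\begin{dfn}
Let $(M,J,\om,\Om)$ be an almost Calabi--Yau 3-fold, where for the moment $M$ may be noncompact. An oriented real 3-plane is {\it special Lagrangian with phase} $e^{i\vartheta}$ if $\om$ vanishes on it and $e^{-i\vartheta}\Om$ is real and positive on it. An {\it SL current\/} is a locally integral 3-current $T$ without boundary, almost all of whose tangent planes are special Lagrangian with one fixed phase. An {\it SL cycle} is an SL current with compact support.

Write $T_{\rm reg}$ for the set of points near which $\supp T$ is an embedded submanifold. We call $T$ {\it nonsingular} at $x$ if $x\in T_{\rm reg}$ and the multiplicity there is one.
\end{dfn}

SL currents are calibrated for a conformal multiple of the K\"ahler metric \cite{HaLa,Joyc1}, and the multiple is constant in our Ricci-flat examples. So the volume and phase of an SL cycle depend only on its homology class. We use these standard facts \cite{Alla,Almg,Fede}.
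\begin{itemize}
\item If the structures converge smoothly, a sequence of SL currents with locally bounded volumes has a subsequence converging to an SL current. The volume measures and supports converge as well.
\item Volume ratios of balls are monotone up to a factor $e^{Cr}$, and tangent cones exist.
\item (Allard.) $T$ is nonsingular wherever a tangent cone is a plane of multiplicity one. If $T_i\to T$ and $T$ is nonsingular at $x$, then near $x$ the $T_i$ are nonsingular for large $i$, and converge smoothly.
\item (Almgren.) $\supp T\sm T_{\rm reg}$ has Hausdorff dimension at most one.
\end{itemize}

\begin{lem}\label{remove}
Let $F\subset M$ be a closed, smooth complex curve, and $T$ an SL current in $M\sm F$ whose volume is locally finite in $M$. Then $T$ is an SL current in $M$.
\end{lem}

\begin{proof}
$\pd T$ is a closed, locally flat 2-chain supported in $F$. By the Constancy Theorem \cite[4.1.31]{Fede} it is a locally constant multiple of $F$. But $\pd T(f\om)=T(\d f\w\om)=0$ for all compactly supported $f$, and $\om|_F>0$.
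\end{proof}

McLean's Implicit Function Theorem argument \cite{McLe}, \cite[\S2.2]{Joyc1}, applied to invariant forms, gives:

\begin{thm}\label{mclean}
Let a finite group act on $M$ preserving $(J,\om,\Om)$, and let $N\to M$ be an equivariant SL immersion of a compact connected $3$-manifold. Suppose the invariant part of $H^2(N,\R)$ is zero. Then the immersion can be perturbed to an equivariant SL immersion for every nearby invariant structure.
\end{thm}

\subsection{The $T^2$-cone}

By a {\it $T^2$-cone} we mean a unitary image, with multiplicity one, of the Harvey--Lawson cone $\{|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\in[0,\infty)\}$ in $\C^3$. It is rigid \cite[\S3.2]{Joyc1}, so every SL cone close enough to a $T^2$-cone is a $T^2$-cone. A {\it $T^2$-cone point\/} of an SL current is a point with a $T^2$-cone as a tangent cone. It is an isolated conical singularity \cite[\S6]{Joyc3}. The next result is due to Imagi \cite{Imag}, the tangent cone at infinity being unique by \cite{Simo}.

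\begin{thm}\label{imagi}
An SL current in $\C^3$ with a $T^2$-cone as a tangent cone at infinity is a translate either of that cone or of a member of its three Harvey--Lawson families of nonsingular smoothings.
\end{thm}

\begin{prop}\label{stable}
Let $T_i\to T$ be SL currents for smoothly converging structures, and $x$ a $T^2$-cone point of $T$. Then in a fixed neighbourhood of $x$, for large $i$, $T_i$ is nonsingular except for at most one $T^2$-cone point.
\end{prop}

\begin{proof}
Let $\Theta>1$ be the density of a $T^2$-cone, and include the factor $e^{Cr}$ in all volume ratios. A current whose volume ratio is almost constant over a wide range of scales is close to a cone. Letting the scale vary continuously and using rigidity, we find $\eta,r_0>0$ with this property, for large $i$ and $x'$ near $x$: if the ratio of $T_i$ in $B_r(x')$ is at least $\Theta-\eta$, then $T_i$ is close to a $T^2$-cone with vertex $x'$ at every scale in $[r/\eta,r_0]$. In particular it is nonsingular on the corresponding annulus.

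Let $r_i$ be the infimum of the radii of balls centred in $\ov B_{r_0}(x)$ with ratio at least $\Theta-\eta$. Then $r_i\to0$, and the infimum is attained at a centre $x_i\to x$, the ratio being read as the density if $r_i=0$. If $r_i=0$ we are done. Otherwise rescale by $r_i^{-1}$ about $x_i$ and take a limit. This has a $T^2$-cone at infinity, and no point of density $\Theta$. By Theorem \ref{imagi} it is nonsingular, and so $T_i$ is nonsingular inside the annulus too.
\end{proof}

\subsection{The counting conjecture}

The part of \cite[Conj.~7.3]{Joyc1} which concerns us is this.

\begin{conj}[Joyce]\label{conj}
For a generic almost Calabi--Yau $3$-fold and $\de\in H_3(M,\Z)$, let $I(\de)=\sum_Nw(N)$, summed over the immersed, possibly singular SL rational homology $3$-spheres $N$ in the class $\de$. Here $w(N)=|H_1(N,\Z)|$ if $N$ is a smooth immersed submanifold which is not a multiple cover. Then $I(\de)$ is unchanged when $\om$ varies and $J,\Om$ are fixed.
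\end{conj}

The weights of singular $N$ are only partly specified in \cite{Joyc1}. All we shall use is that $w(N)\ge0$ when $N$ is embedded with one $T^2$-cone point. Other singular $N$ may have weights of either sign. To avoid choosing a definition of singular homology sphere, we use the following.

\begin{dfn}
An SL cycle $T$ {\it has a handle} if $T_{\rm reg}$ contains a closed oriented surface and a loop with nonzero intersection number. Then every Hausdorff space containing $T_{\rm reg}$ as an open set has $b^1>0$, so $T$ is not a homology sphere.
\end{dfn}

\section{SL cycles in a local model}
\label{s3}

\subsection{Setting up the problem}

\begin{dfn}
Identify $\R^2$ with $\C$, and write $u\cdot v$ for the Euclidean product. Let $p_1,p_2,p_3$ be the cube roots of unity in anticlockwise order, with indices taken modulo 3, and let $\De$ be their convex hull. Put
\[
p_*=\ep(2p_1+p_2),\qquad P=\{p_1,p_2,p_3,p_*\},
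\]
where $\ep\in(0,\frac18]$ will be fixed in \S\ref{s43}. On $\R^2\times\R$, with coordinates $(u,\mu)$, put $V_p=\frac12(|u-p|^2+\mu^2)^{-1/2}$ and $V=\sum_{p\in P}V_p$.

Let $Y$ be the Gibbons--Hawking space of $V$. It has a $\U(1)$-action with quotient map $(u,\mu)$, which is free except at four fixed points, identified with $P$. With $\theta$ a connection form satisfying $\d\theta=*\d V$, its hyperk\"ahler structure is
\[
\om_Y=\d\mu\w\theta+V\d u_1\w\d u_2,\qquad
\Om_Y=(\d u_1+i\,\d u_2)\w(\theta-iV\d\mu).
\]
As a complex surface $Y$ is $\{x_1x_2=\prod_p(u-p)\}$. Exchanging $x_1,x_2$ is an isometry $\si$ which fixes $u$ and changes the signs of $\mu,\theta$. Its fixed curve $B$ lies in $\{\mu=0\}$. It is the double cover of the $u$-plane branched over $P$, with deck transformation $-1\in\U(1)$.

Put $q_k=-p_k$ and $\De^*=-\De$. Let $\La$ be the lattice generated by the $2(p_j-p_k)$, and $E=\R^2/\La$, with coordinate $y$. Let $\si(y)=2q_1-y$. The fixed points are $q_1,q_2,q_3$ and one more point $q_*$. For $s>0$ give $Y\times E$ the Ricci-flat structure
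\begin{equation}\label{product}
\om^s=\om_Y+s\,\d y_2\w\d y_1,\qquad \Om=\Om_Y\w(\d y_2+i\,\d y_1).
\end{equation}
The diagonal action of $\si$ preserves this, and has fixed set $F=B\times\{q_1,q_2,q_3,q_*\}$. Translations by $\frac12\La$ commute with $\si$.
\end{dfn}

Only the K\"ahler form depends on $s$. Next we specify a homology class. Put $e_{p_j}=p_{j+1}-p_{j+2}=\sqrt3\,ip_j$ and $e_{p_*}=0$. Throughout, $f$ denotes a smooth function of $u$ which is locally constant near $P$. The form
\[
\chi_f=\d f\w\theta+\textstyle\sum_p\bigl(f-f(p)\bigr)*\d V_p
\]
is smooth and closed on $Y$, and restricts to $\d f\w\theta$ on $\{\mu=0\}$. Integrating over the spheres above the segments joining points of $P$ shows that the $[\chi_f]$ depend only on $f|_P$ modulo constants, and span $H^2(Y,\R)$. So we may define $\de'\in H_3(Y\times E,\R)$ by the $\R^2$-valued equation
\[
\de'\cdot[\chi_f\w\d y]=4\pi\textstyle\sum_pf(p)e_p.
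\]

\subsection{Reduction to four dimensions}

On $Z=(\R^2\sm P)\times E$, with $V=V(u,0)$, define
\begin{gather*}
\al=\d u_1\w\d y_2-\d u_2\w\d y_1,\qquad
\be=\d u_1\w\d y_1+\d u_2\w\d y_2,\\
\bar\om=V\d u_1\w\d u_2-s\,\d y_1\w\d y_2 .
\end{gather*}
On $\{\mu=0\}$ we have $\om^s=\bar\om$ and $\Om=-\theta\w(\al+i\be)$. So the preimage of a surface in $Z$ is special Lagrangian with phase 1 exactly when $\bar\om=\be=0$ and $\al>0$ on the surface. This says that the surface is holomorphic for the almost complex structure
\[
\J(v,v')=\bigl(\sqrt{s/V}\,iv',\ \sqrt{V/s}\,iv\bigr),
\]
which is compatible with the symplectic form $\al$.

\begin{dfn}
A closed, locally integral, $\J$-holomorphic 2-current $S$ in $Z$ is {\it admissible} if $u$ is bounded on its support, $\si_*S=-S$, and
\begin{equation}\label{periods}
\textstyle\int_S\d f\w\d y=2\sum_pf(p)e_p\quad\text{for all }f.
\end{equation}
\end{dfn}

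Proposition \ref{exist} below, whose proof does not use the next result, gives an SL cycle of phase 1 in $\de'$. So every SL cycle in $\de'$ has phase 1.

\begin{prop}\label{reduce}
Every $\si$-invariant SL cycle $T$ in the class $\de'$ is the preimage in $\{\mu=0\}$ of an admissible current.
\end{prop}

\begin{proof}
The moment map $\mu$ is harmonic and has $J$-invariant Hessian. So its Hessian has zero trace on Lagrangian planes. The first variation of $T$ along $\mu\na\mu$ is therefore $\int|\na^T\mu|^2$, and this must vanish. Hence the generator $\pm J\na\mu$ of the action is tangent to $T$, and as $\pd T=0$, the current $T$ is $\U(1)$-invariant.

Also $h(\mu)T$ is closed for any smooth $h$. Since $\Om$ is exact on $\{\mu>0\}$ and on $\{\mu<0\}$, $T$ has no volume there. The surfaces $P\times E$ carry no volume either. So $T$ is the preimage of a current in $Z$, and \eqref{periods} restates $[T]=\de'$.
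\end{proof}

By \cite{RiTi,Taub}, an admissible current is a locally finite sum of $\J$-holomorphic curves with positive multiplicities. For a unit vector $\nu\in\R^2$, the locally defined map
\[
\pi_\nu(u,y)=(u\cdot\nu,\ y\cdot i\nu)
\]
has $\J$-holomorphic fibres. Positivity of intersections \cite{MiWh} shows that on a curve not contained in a fibre, $\pi_\nu$ is open and has positive local degree. This degree is one only where the curve is immersed and transverse to the fibre. Hence:

\begin{lem}\label{degree}
Let $S'$ be an open part of $S$ on which $\pi_\nu$ is defined, with values in a plane or cylinder. Suppose no open part of $S'$ lies in a fibre, and almost every value is taken at most once, with multiplicity. Then $S'$ is an embedded surface of multiplicity one, and $\pi_\nu$ maps it diffeomorphically onto an open set.
\end{lem}

\subsection{The classification of admissible currents}

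Put $\ell_k(u)=q_k\cdot u-\frac12$ and $\psi=\max_k\ell_k$. Then $\De=\{\psi\le0\}$, and $\ell_k$ vanishes on the edge $[p_{k+1},p_{k+2}]$. For a convex function $\vp$ we write $\pd\vp$ for its subdifferential and ${\rm MA}(\vp)$ for its Monge--Amp\`ere measure, as in \cite{Figa}.

\begin{thm}\label{class}
Let $S$ be admissible. Then $S$ is an embedded surface of multiplicity one. After translating $S$ by an element of $\frac12\La$, there is a convex function $\vp\ge\psi$ on $\R^2$, equal to $\psi$ outside $\De$, with the following properties. Write $W=\{\vp>\psi\}$ and $C_k=\{\vp=\ell_k\}$.
\begin{itemize}
\item[\rm(a)] $W$ is star-shaped about $0$. The function $\vp$ is $C^1$ on $\De^\circ\sm\{p_*\}$, and on $W\sm\{p_*\}$ it is smooth with $\det\na^2\vp=V/s$.
\item[\rm(b)] $S$ is the closure in $Z$ of $G\cup\si G$, where $G$ is the graph $y=\na\vp(u)$ over $W\sm\{p_*\}$. On $G$, $y$ lies in the interior of $\De^*$.
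\item[\rm(c)] Every $\pi_\nu$ is injective on $G$. For $\nu_k=-ip_k$, the map $\pi_{\nu_k}:S\to\R\times\R/3\Z$ is injective.
\item[\rm(d)] $\{u:(u,q_k)\in\ov G\}=\ov W\cap C_k$, and this is an arc $A_k$ from $p_{k+1}$ to $p_{k+2}$.
\end{itemize}
\end{thm}

\begin{proof}
{\it Step 1.} As $\La\cdot p_k=3\Z$, the map $\pi_{\nu_k}$ is globally defined. The four numbers $p\cdot\nu_k$, $p\in P$, are distinct, and the extreme ones are $\pm\sqrt3/2$. Call the other values of $a=u\cdot\nu_k$ {\it ordinary}. Every component of a fibre in $Z$ is unbounded, so by unique continuation no open part of $S$ lies in a fibre. Over ordinary $a$ the map is proper on $S$, and by \eqref{periods} its degree is $\frac23\sum_{p\cdot\nu_k>a}e_p\cdot p_k$. This is 1 for $|a|<\sqrt3/2$ and 0 otherwise. By Lemma \ref{degree}, $S$ is embedded and $\pi_{\nu_k}$ is injective on it.

The lines $y\cdot p_k\in\frac12+\frac32\Z$, $k=1,2,3$, cut $E$ into eight triangles whose vertices are the fixed points of $\si$. Four are translates of $\De^*$ by $\frac12\La$, and $\si$ takes these to the other four. If $x\in S$ lies over one of the lines then $\pi_{\nu_k}(\si x)=\pi_{\nu_k}(x)$, so $\si x=x$. Thus {\it $S$ has no points over the open edges}. Let $S^\circ$ be the dense part of $S$ over the open triangles.

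\smallskip
{\it Step 2.} Let $G$ be a component of $S^\circ$. Replacing it by $\si G$ and translating, we may suppose it lies over $\De^*$. Then $G$ is bounded, and closed in $(\R^2\sm P)\times(\R^2\sm\{q_1,q_2,q_3\})$. For smooth $g(y)$, the integral $\int_G\d f\w\d g$ vanishes if $f=0$ on $P$, or if $g=0$ at the $q_k$. This follows from Stokes' Theorem when $g$ is locally constant near the $q_k$, and in general by approximation. So the integral is $\sum b_{pk}f(p)g(q_k)$, for a matrix $b$ whose rows and columns sum to zero. It is determined by the vectors $e'_p=\sum_kb_{pk}q_k$.

For ordinary $|a|<\sqrt3/2$, the level set $\{u\cdot\nu_k=a\}$ in $S$ is a circle. It meets $S^\circ$ in two arcs, which are exchanged by $\si$ and have the same $\int\d y$. At most one lies in $G$. Therefore
\[
\sum_{p\cdot\nu_k>a}e'_p=
\begin{cases}\sum_{p\cdot\nu_k>a}e_p\ne0&\text{if $G$ meets this level,}\\ 0&\text{otherwise,}\end{cases}
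\]
and likewise for the sums over $p\cdot\nu_k<a$. Taking $a$ near the extreme values gives $e'_{p_j}=m_je_{p_j}$ with $m_j\in\{0,1\}$. For each $k$, some level separates $p_k$ and one other vertex $p_j$ from the rest of $P$, and then $m_j=m_k$. So $m_1=m_2=m_3$, and $e'_{p_*}=0$. As $G$ meets some ordinary level, the $m_j$ are 1. Thus $G$ meets all these levels, $S^\circ=G\cup\si G$, and
\begin{equation}\label{bilinear}
\textstyle\int_G\d f\w\d g=\sum_{j=1}^3f(p_j)\bigl(g(q_{j+2})-g(q_{j+1})\bigr).
\end{equation}
Taking $f,g$ with small supports shows that $(p_j,q_k)\in\ov G$ for all $j\ne k$.

\smallskip
{\it Step 3.} If $f,g$ take only the values $0,1$ at the $p_j,q_k$ then \eqref{bilinear} is $0$ or $\pm1$. So each $\pi_\nu:G\to\R^2$ has degree at most one away from finitely many lines. No open part of $G$ lies in a fibre. For otherwise $S$ would contain $\{u\}\times l$ for a whole line $l$ in $E$, and $l$ meets an open edge. By Lemma \ref{degree}, each $\pi_\nu$ is an injective local diffeomorphism on $G$. This proves (c).

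Now $(u-u')\cdot(y-y')=0$ if and only if $(u,y)$ and $(u',y')$ lie in one fibre of some $\pi_\nu$. So this product is nonzero for distinct points of $G$, and has constant sign as $G$ is a connected surface. It is positive for $(p_1,q_2),(p_2,q_1)\in\ov G$. Hence
\begin{equation}\label{monotone}
(u-u')\cdot(y-y')\ge0\quad\text{for all }(u,y),(u',y')\in G.
\end{equation}
Similarly $u:G\to\R^2$ is an injective local diffeomorphism.

\smallskip
{\it Step 4.} With $\nu=\nu_3$, write $u=a\nu+a'i\nu$ and $y=b'\nu+b\,i\nu$. Then $(a,b)$ identifies $G$ with the rectangle $|a|<\sqrt3/2$, $-1<b<\frac12$, less a closed subset of two vertical lines. At a missing point $u$ tends to the point of $P$ on that level, so $a'$ extends continuously. The bounded 1-form $b'\d a-a'\d b$ is closed on $G$ since $\be=0$. It is therefore weakly closed on the rectangle, and equals $\d\Phi$ with $\Phi$ Lipschitz.

By \eqref{monotone}, $\Phi$ is convex in $a$ and concave in $b$. So $\sup_b(\Phi(a,b)+a'b)$ is a convex function of $u$, which has $y$ as a subgradient at $u$ for each $(u,y)\in G$. Let $\vp$ be the supremum on $\R^2$ of the corresponding supporting affine functions. Then $\ov G$ lies in the graph of $\pd\vp$, and $\pd\vp$ takes values in $\De^*$.

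Since $q_k\in\pd\vp(p_j)$ for $j\ne k$, the function $\vp$ is constant on $\pd\De$. Normalize the constant to be zero. Then $\vp\ge\psi$. As $\psi+\frac12$ is the support function of $\De^*$, the difference $\vp-\psi$ is nonincreasing along rays from 0. So $\vp=\psi$ outside $\De$, and $W$ is star-shaped.

On the open set $u(G)$ the function $\vp$ is smooth and its gradient is not a vertex of $\De^*$, so $u(G)\subseteq W\sm\{p_*\}$. A point of $\ov G\sm G$ with $u\notin P$ has $y=q_k$ for some $k$, and then $u\in C_k$. So $u(G)$ is also closed in the connected set $W\sm\{p_*\}$. This proves (b), and $\bar\om=0$ is the equation in (a).

Finally, the convex sets $C_k,C_l$ meet in $\De$ only at a vertex $p_j$. For otherwise they would cover a neighbourhood of $p_j$ in $\De$, whereas $p_j\in\ov W$. So at a point of $(C_k\cap\De)\sm P$ every limit of gradients is $q_k$. This gives the $C^1$ statement, and the equality in (d) away from $P$. The set $\ov W\cap C_k$ is the boundary of the convex set $C_k\cap\De$ less the open edge, or the edge itself if $C_k\cap\De$ has no interior. So it is an arc, and (d) follows by taking closures.
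\end{proof}

\section{Varying the K\"ahler form in the model}
\label{s4}

We compare the two values $s_-=\ep^2$ and $s_+=400$.

\subsection{The free boundary when $s=s_-$}

\begin{dfn}\label{kappa}
The compact star-shaped set
\[
A=\{a_1p_1+a_2p_2:a_1,a_2\ge0,\ a_1+a_2\le1,\ a_1a_2\le\tfrac32\ep^2\}
\]
contains $p_1,p_2$ but not $p_3,p_*$. Choose a simple loop in $\R^2$ with $A$ inside it and $p_3,p_*$ outside. It encloses two branch points, so it lifts to a loop $\ka$ in $B$. Put $\ka_k=\ka\times\{q_k\}\subset F$ for $k=1,2,3$.
\end{dfn}

\begin{prop}\label{small}
When $s=s_-$, every $\si$-invariant SL cycle in the class $\de'$ is disjoint from at least one of $\ka_1,\ka_2,\ka_3$.
\end{prop}

\begin{proof}
Apply Proposition \ref{reduce} and Theorem \ref{class}. The cycle given by $\vp$ misses $Y\times\{q_*\}$. So each of its nontrivial translates misses some $Y\times\{q_k\}$. It remains to show that $A_3\subseteq A$, for then the cycle itself misses $\ka_3$.

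The set $C_3$ lies in the cone spanned by $p_1,p_2$, on which $\psi=\ell_3$. Suppose $u=a_1p_1+a_2p_2\in W$ with $a_1,a_2>0$. Some affine function is zero at $u$ and negative on $C_3\cap\De$, and so at $p_1,p_2$. It must be positive at 0, and so nonnegative on the parallelogram with vertices $0,a_1p_1,u,a_2p_2$. This parallelogram therefore lies in $W$. As $V\ge1$ on $\De$,
\[
\tfrac{\sqrt3}2a_1a_2\le\textstyle\int_WV\le s\area(\De^*)=\tfrac{3\sqrt3}4\ep^2 .
\]
So $a_1a_2\le\frac32\ep^2$, as required.
\end{proof}

\subsection{Solving the obstacle problem}

\begin{prop}\label{exist}
For each $s>0$ there is a $\si$-invariant SL cycle of phase $1$ in the class $\de'$ whose function $\vp$ satisfies $\vp(p_*)=\psi(p_*)$.
\end{prop}

\begin{proof}
Consider the convex functions $v\ge\psi$ on $\R^2$ which equal $\psi$ outside $\De$ and at $p_*$, and satisfy ${\rm MA}(v)\le V/s$ on $\R^2\sm P$. One is $\max(\psi,c_1\ell_1,c_2\ell_2)$ with $c_k=\ell_3(p_*)/\ell_k(p_*)\in(0,1)$, whose measure is supported on $P$. They form a compact set, so some $v$ minimizes $\int_\De v$.

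We use Perron's argument, as in \cite{Savi}. In a small disc in $\{v>\psi\}$, replace $v$ by the solution $v'\le v$ of ${\rm MA}(v')=V/s$ with the same boundary values, and take the convex envelope. The result lies between $\psi$ and $v$. Almost every slope supports it at a single point, and is there a subgradient of $v'$ inside the disc, or of $v$ elsewhere. So the envelope is a competitor, and $v'=v$. Thus ${\rm MA}(v)=V/s$ on $\{v>\psi\}$.

The graph $\Gamma$ of $\pd v$ is a Lipschitz surface without boundary in $\R^4$, on which $\be=0$ and $\al>0$. The forms $\d u_1\w\d u_2$ and $\d y_1\w\d y_2$ define nonnegative measures on $\Gamma$, which project to Lebesgue measure and ${\rm MA}(v)$. Away from $P$ both projections are absolutely continuous, so both measures are carried by the points where $v$ is differentiable. Hence $\bar\om=0$ on $\Gamma$ over $\{v>\psi\}$.

Let $\Gamma'$ be the part of $\Gamma$ with $u\in\De\sm P$ and $y\ne q_1,q_2,q_3$. Its points with $v=\psi$ lie over the boundaries of three convex sets, which have measure zero. So $\Gamma'$ is $\J$-holomorphic. Just outside each open edge of $\De$ we have $y=q_k$, so in $Z$ the flat chain $\pd\Gamma'$ is supported in the fixed set of $\si$. Therefore $S=\Gamma'-\si_*\Gamma'$ is closed in $Z$.

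The integral $\int_{\Gamma'}\d f\w\d y$ equals the integral over $\Gamma\cap\{u\in\De\}$. By Stokes' Theorem we may compute this with $\max(\psi,0)$ in place of $v$, and get $\sum_k(f(p_{k+2})-f(p_{k+1}))p_k=\sum_pf(p)e_p$. So $S$ is admissible. Its function $\vp$ has the same gradient as $v$ on $W\sm\{p_*\}$, and both vanish at $p_1\in\ov W$. So $\vp=v$ on $W$, and $p_*\notin W$.

As $\al$ is $\frac23$ of the sum of the pull-backs of the area form by the $\pi_{\nu_k}$, we have $\int_S\al<\infty$. By Lemma \ref{remove} applied to $P\times E$, the preimage of $S$ is an SL cycle.
\end{proof}

\subsection{Regularity and topology when $s=s_+$}
\label{s43}

Let $T$ be the cycle given by a function $\vp$ as in Theorem \ref{class}. It is nonsingular away from $P\times E$. By symmetry it is enough to study the points $x=(p,y_0)\in\ov G$ with $p\in P$. A tangent cone at $x$ is $\U(1)$-invariant. It reduces to a current $S_\infty$ in $(\R^2\sm\{0\})\times\R^2$, which is $\J$-holomorphic for $V=1/(2|u|)$ and is a limit of the images of $S$ under $(u,y)\mapsto(r^{-2}(u-p),r^{-1}(y-y_0))$. Two properties pass to the limit:
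\begin{itemize}
\item[(P1)] Each $\pi_{\nu_k}$ takes almost every value at most once on $S_\infty$, with multiplicity.
\item[(P2)] If $y_0$ is not a vertex of $\De^*$, so that $S=G$ near $x$, then the same is true of every $\pi_\nu$, and \eqref{monotone} holds on $S_\infty$.
\end{itemize}
For a unit vector $n$ let $H_n=\{u\in(0,\infty)n,\ y\in\R\,in\}$. Its preimage is a 3-plane. If $n'\ne\pm n$, the 3-planes of $H_n,H_{n'}$ are transverse, and \eqref{monotone} fails on $H_n\cup H_{n'}$. The next lemma may be compared with \cite[\S5]{Joyc2}.

\begin{lem}\label{cones}
Each component of $S_\infty$ is some $H_n$, or projects onto the whole punctured $u$-plane. If the second case occurs and\/ {\rm(P2)} applies, the tangent cone is a $T^2$-cone.
\end{lem}

\begin{proof}
$S_\infty$ is tangent to $(2u,y)$, and so to $\J(2u,y)$. Thus it is invariant under the flow $\dot u=siy$, $\dot y=iu/|u|$. This preserves $u\cdot y$ and $2|u|+s|y|^2$, and $\arg u$ has derivative $s\,u\cdot y/|u|^2$. If $u\cdot y=0$ we get $H_n$. Otherwise $|u|$ is bounded above and below on the orbit, and $\arg u$ takes all values.

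In the second case the component is locally a graph over the $u$-plane. By (P2) it is a single-valued graph, it is all of $S_\infty$, and it has multiplicity one. So on an orbit $z=1/|u|$ is a $2\pi$-periodic function of $\arg u$. From $\ddot u=-su/|u|$ we get $z''+z=cz^{-2}$ with $c>0$, and hence
\[
(z')''+(1+2cz^{-3})z'=0,\qquad (zz')''+(4-cz^{-3})zz'=0.
\]
If $z$ is not constant, Sturm comparison shows that consecutive zeros of $z'$ are more than $\pi/2$ and less than $\pi$ apart. The least period of $z$ then lies in $(\pi,2\pi)$, which is impossible. So $z$ is constant, $y=u/\sqrt{s|u|}$, and this is a $T^2$-cone.
\end{proof}

\begin{thm}\label{large}
Let $s=s_+$, and let $\ep$ be sufficiently small. Let $T$ be the cycle given by a function $\vp$ as in Theorem \ref{class}.
\begin{itemize}
\item[\rm(a)] If $p_*\in W$, then $T$ is nonsingular except for at most one pair $x,\si x$ of $T^2$-cone points, which are not in $F$.
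\item[\rm(b)] If $p_*\notin W$, then $T$ is the image of a $\si$-equivariant immersion of a compact $3$-manifold $\ti N$, with $\ti N/\si\cong\mathcal S^3$. It is nonsingular except for one transverse double point, at $(p_*,q_3)$. The preimage of $F$ is the fixed set of $\si$ in $\ti N$. This consists of four circles, mapping to embedded circles $\ga_1\subset B\times\{q_1\}$, $\ga_2\subset B\times\{q_2\}$ and $\ga_3,\ga_4\subset B\times\{q_3\}$. The intersection numbers
\[
\ga_1\cdot\ka_1,\qquad\ga_2\cdot\ka_2,\qquad\ga_3\cdot\ka_3,\qquad\ga_4\cdot\ka_3
\]
in $F$ are all odd. In $\ti N/\si$, the two preimages of the double point are separated by a $2$-sphere disjoint from the fixed circles.
\end{itemize}
\end{thm}

\begin{proof}
{\it Step 1.} Let $p=p_j$. On $S_\infty$, $u$ lies within $\pi/6$ of the direction $-p_j$. By Lemma \ref{cones}, $S_\infty$ is a sum of half-planes $H_n$. For $k\ne j$ they all have the same image under $\pi_{\nu_k}$, an open half-plane. By (P1) there is only one, with multiplicity one. So $T$ is nonsingular at $x$.

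\smallskip
{\it Step 2.} Put $Q=\pd\vp(p_*)$. Suppose $p_*\notin W$, so that $\vp(p_*)\le-\frac14$. As $\vp=0$ on $\pd\De$ and $\De$ has diameter $\sqrt3$, every $y$ with $|y|<1/(4\sqrt3)$ is a subgradient at an interior point. So
\begin{equation}\label{alex}
\frac\pi{48}\le\area(Q)+\frac1s\int_\De V\le\area(Q)+\frac{4\sqrt3\,\pi}{400},
\end{equation}
and $\area(Q)>0$.

\smallskip
{\it Step 3.} We prove (a) when $\area(Q)=0$. Suppose it fails for a sequence $\ep\to0$. A subsequence of the functions converges to a convex $\vp_0\ge\psi$, zero on $\pd\De$, with ${\rm MA}(\vp_0)\le V/s$ on $\De^\circ$ and equality on $\{\vp_0>\psi\}$. Here $V$ is formed with $p_*=0$. Such a function is unique, by the comparison principle on the set where one exceeds another. So $\vp_0$ is invariant under rotation by $2\pi/3$.

The convex set $\pd\vp_0(0)$ is invariant and has area zero, so it is $\{0\}$. By the argument for \eqref{alex}, $\vp_0(0)>\psi(0)$. Near $(u,y)=(0,0)$ the limit of the cycles is thus the preimage of the graph of $\na\vp_0$, and (P2) holds at this point. Its $S_\infty$ is invariant under the rotation, so contains no $H_n$. By Lemma \ref{cones} the limit has a $T^2$-cone point. Proposition \ref{stable} now gives (a) for small $\ep$, a contradiction.

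\smallskip
{\it Step 4.} Suppose $\area(Q)>0$, and let $p=p_*$. On $G$ we have $(u-p_*)\cdot(y-y')\ge0$ for all $y'\in Q$. So on $S_\infty$ we have $u\cdot(y_0-y')\ge0$. This confines $u$ to a convex cone containing no line. Thus $S_\infty$ is a sum of half-planes $H_n$, with no two $n$ opposite. If $y_0$ is not a vertex then by (P2) there is only one, with multiplicity one, and $T$ is nonsingular at $x$. A vertex lies in $Q$ only if $p_*\notin W$, and it is then $q_3$. This completes (a).

At $x=(p_*,q_3)$, the line $\R\,in$ lies within $\pi/6$ of $\R p_3$, since $y\in\De^*\cup\si\De^*$. So $n\cdot\nu_3\ne0$, and by (P1) every tangent cone is one plane or two transverse planes, with multiplicity one. In the latter case $T$ is nonsingular with two components in a punctured ball. Each is an SL current of density one at $x$, and so is nonsingular there. Both are preserved by $\si$ and $\U(1)$. We obtain an equivariant immersion of a compact $\ti N$, injective except possibly over $x$, for which the preimage of $F$ is the fixed set of $\si$. As $\si$ preserves orientation, this is a closed 1-manifold.

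\smallskip
{\it Step 5.} By Theorem \ref{class}(d), $T$ meets $B\times\{q_k\}$ in the preimage of $A_k$. For $k=1,2$ this is a circle $\ga_k$. As $Q$ is not a point, $p_*$ is not interior to $C_3$, so $p_*\in A_3$. The preimage of $A_3$ is therefore a figure eight $\ga_3\cup\ga_4$, lying over arcs from $p_1$ to $p_*$ and from $p_*$ to $p_2$. So $x$ is a double point. Each sheet is preserved by $-1\in\U(1)$, so its fixed curve double covers just one of the two arcs. Thus $\ga_3,\ga_4$ come from distinct circles in $\ti N$.

Each of the four arcs has one end in $\{p_1,p_2\}$ and the other in $\{p_3,p_*\}$. So it crosses the loop of Definition \ref{kappa} an odd number of times. Each crossing lifts to exactly one point of $\ka$. Hence the intersection numbers are odd.

The quotient $\Si$ of $\ti N$ by $\U(1)$ and $\si$ is a compact surface with interior $G\cong W$, and so is a disc. Its boundary consists of the four arcs above, alternating with four arcs over the points of $P$. The fibres of $\ti N/\si\to\Si$ are circles over the interior, and intervals or points over the boundary. So the preimage of a smaller disc is a solid torus, with fundamental group generated by the fibre. The preimage of a collar has the homotopy type of $\pd\Si$. Each generator is trivial in the other piece, so $\ti N/\si$ is simply connected, and is $\mathcal S^3$. Finally, take an arc across $\Si$ joining the boundary arcs over $p_*$ and $p_3$. Its preimage is the required 2-sphere.
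\end{proof}

We fix such an $\ep$ from now on.

\section{Passing to a K3 surface}
\label{s5}

We first realize $Y$ as a bubble. A general description of the bubbles of polarized K3 surfaces by their periods is given by Tazoe \cite{Tazo}.

\begin{prop}\label{k3}
For a sequence $\la\to0$ there are projective K3 surfaces $K_\la$, each with a Ricci-flat K\"ahler form, a holomorphic $2$-form, and an involution $\si$ preserving the first and negating the second, such that:
\begin{itemize}
\item[\rm(i)] The $K_\la$ have uniformly bounded geometry, and converge smoothly and $\si$-equivariantly to $(Y,\om_Y,\Om_Y)$ about suitable base points.
\item[\rm(ii)] About points whose distance from the base points tends to infinity, the only limit is flat $\R^4$.
\end{itemize}
\end{prop}

\begin{proof}
In the K3 lattice choose $h$ with $h^2=2$, and a primitive sublattice $L\subset h^\perp$ isometric to the $A_3$ lattice $H_2(Y,\Z)$. Let $\varpi\in L\otimes\C$ represent the periods of $\Om_Y$. The periods of $\om_Y$ are zero. Choose a very general period $\Om_0$ orthogonal to $h$ and $L$, and put $\Om_\la=\Om_0+\la^2\varpi+c\la^4\ov\Om_0$, with $c$ chosen so that $\Om_\la^2=0$.

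The classes of square at least $-2$ with bounded pairings against $h$ and $\Om_\la$ lie in a finite set. So {\it those whose pairings tend to zero lie in $L$}. The roots of $L$ have nonzero periods of order $\la^2$. By the surjectivity of the period map and the Torelli Theorem \cite{Huyb}, there is a K3 surface $K_\la$ with period $\Om_\la$ and ample class $h$, and an involution $\si$ acting as $1$ on $h$ and $-1$ on $h^\perp$. Give it the Ricci-flat metric in the class $h$.

These metrics converge without collapsing to an orbifold \cite{Ande,KoTo}. Rescaling at points of maximal curvature gives a nonflat hyperk\"ahler ALE limit $Y'$ \cite{BKN}. By \cite{Kron}, $H_2(Y',\Z)$ is spanned by roots with nonzero periods. In $K_\la$ these must lie in $L$, so the length scale is comparable to $\la$. From now on we multiply the metric and forms of $K_\la$ by $\la^{-2}$.

Each root of $L$ is the class of a curve which is holomorphic for one of the compatible complex structures. Its components have classes in $L$, and have bounded area, and so bounded diameter. As $L$ is irreducible, the union of all these curves is connected. Any nonflat pointed limit contains a cycle in a nonzero class of $L$, which must meet this union. This proves (ii), and shows that $H_2(Y',\Z)=L$. By Kronheimer's Torelli Theorem \cite{Kron}, $Y'\cong Y$.

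By (ii), the involutions converge to an involution of $Y$. Its composite with the involution $\si$ of $Y$ preserves $\om_Y,\Om_Y$ and acts trivially on $H_2$. So it preserves the oriented spheres over the segments joining points of $P$. It therefore fixes $p_1$ and acts on $T_{p_1}Y$ as an element of $\U(1)$, and so lies in $\U(1)$. Thus the limit involution is conjugate to $\si$ by $\U(1)$. As nearby actions of $\Z_2$ are conjugate, we may take the convergence to be equivariant.
\end{proof}

Give $K_\la\times E$ the structures \eqref{product}, and again write $F$ for the fixed set of $\si$. For small $\la$ the class $\de'$ and the loops $\ka_k$ make sense in $K_\la\times E$.

\begin{dfn}\label{tame}
A $\si$-invariant SL cycle $T$ is {\it tame} if one of the following holds.
\begin{itemize}
\item[(1)] $(T_{\rm reg}\sm F)/\si$ contains a closed oriented surface and a loop with nonzero intersection number.
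\item[(2)] $T$ is nonsingular except for at most one pair of $T^2$-cone points, not in $F$.
\item[(3)] $T$ is the image of a connected $\ti N$, and is nonsingular except for one transverse double point in $F$ with $\si$-invariant sheets. Its two preimages are separated in $\ti N/\si$ by a 2-sphere disjoint from $F$.
\end{itemize}
\end{dfn}

\begin{prop}\label{compact}
For small $\la$, the following hold in $X=K_\la\times E$.
\begin{itemize}
\item[\rm(a)] When $s=s_-$, every $\si$-invariant SL cycle in $\de'$ misses one of $\ka_1,\ka_2,\ka_3$.
\item[\rm(b)] When $s=s_+$, there is an equivariant SL immersion $\ti N\to X$ in $\de'$ with $\ti N/\si\cong\mathcal S^3$. The preimage of $F$ is the fixed set of $\si$, and consists of four circles with the intersection properties of Theorem \ref{large}{\rm(b)}.
\item[\rm(c)] When $s=s_+$, every $\si$-invariant SL cycle in $\de'$ is tame.
\end{itemize}
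\end{prop}

\begin{proof}
Part (b) follows from Proposition \ref{exist} and Theorems \ref{large}(b) and \ref{mclean}.

Let $T_\la$ be $\si$-invariant SL cycles in $\de'$. Their volumes are bounded, so the components of their supports have bounded diameter. By Proposition \ref{k3}(ii), a component far from the base point would lie in the product of a ball with $E$. This is impossible, as $\Om$ is exact there. So a subsequence converges to a $\si$-invariant SL cycle $T$ in $Y\times E$. It has class $\de'$, since $H_2(Y)$ injects into $H_2(K_\la)$. Now (a) follows from Proposition \ref{small}.

When $s=s_+$, $T$ is of type (2) or (3) by Theorem \ref{large}. Type (2) passes to $T_\la$ by Allard's Theorem and Proposition \ref{stable}. For type (3), let $U$ be a small ball about the double point, and put $O=U\cap(T_\la)_{\rm reg}\sm F$. The rest of $U\cap\supp T_\la$ has zero 2-dimensional measure, by Almgren's Theorem and because $F$ is nowhere tangent to a Lagrangian. So each component of $O$ carries a current without boundary in $U$.

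Choose a point of $O$ near each sheet of $T$, away from $F$. If the two points lie in the same component, a path between them in $O$ closes up to a loop with intersection number $\pm1$ with the separating sphere. Then $T_\la$ is of type (1). Otherwise $T_\la$ is the sum in $U$ of two SL currents converging to the two sheets. By Allard's Theorem it is then of type (3).
\end{proof}

We fix such a $\la$ from now on.

\section{Desingularizing the quotient}
\label{s6}

\subsection{The Ricci-flat metrics}

\begin{dfn}
Let $M$ be the quotient by $\si$ of the blow-up of $X$ along $F$. It is a simply connected projective 3-fold, and $\Om$ descends to a holomorphic volume form on it \cite{Borc,Vois}. The exceptional divisor $D$ is a $\CP^1$-bundle over $F$. For a loop $c\subset F$ let $D_c$ be its preimage in $D$, which is a 3-cycle in $M$. None of this depends on $s$.

Fix $s$, and write $\om=\om^s$. K\"ahler normal coordinates at the points $b\in F$ give a $\si$-equivariant tubular neighbourhood of $F$, with points $(b,\ze)$, which is holomorphic in the normal variable $\ze$. It therefore identifies $M$ near $D$ with the bundle over $F$ of resolutions $T^*\CP^1$ of $\C^2/\{\pm1\}$. Extend $r=|\ze|$ to an invariant function, positive away from $F$, and put $\rho=(r^4+t^4)^{1/4}$ for $t>0$.

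Let ${\rm EH}_t$ be $T^*\CP^1$ with the Eguchi--Hanson form $\frac i2\pd\bar\pd f_t(r^2)$, where
\[
f_t(x)=(x^2+t^4)^{1/2}-t^2\sinh^{-1}(t^2/x).
\]
Near a point over $b\in F$, a normal coordinate on $F$ centred at $b$ and a unitary frame identify $M$ with $\C\times{\rm EH}_t$. We call the resulting structure the {\it product structure} at that point. A tensor is $O(h)$ if $\rho^k|\na^k(\cdot)|\le C_kh$ for all $k$, with $C_k$ independent of $t$.
\end{dfn}

The following is a simple case of a familiar kind of gluing; compare \cite{JoKa}.

\begin{prop}\label{metric}
For small $t$ there is a Ricci-flat K\"ahler form $\om_t$ on $M$ such that\/ {\rm(i)} $\om_t-\om=O(t^4\rho^{-4})$ where $r\ge t$, and\/ {\rm(ii)} at each point near $D$, the structure $(\om_t,\Om)$ differs from the product structure by $O(\rho)$.
\end{prop}

\begin{proof}
Locally $\om=\frac i2\pd\bar\pd v$ with $v$ invariant, and
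\[
v=v_0(b)+\Re v_1(b)(\ze,\ze)+r^2+e_v,
\]
where $v_1$ is complex bilinear and $e_v$ vanishes to fourth order on $F$. The first two terms are smooth on $M$. So is the difference of two choices of $v$, being pluriharmonic. Patching the $e_v$ by a partition of unity on $F$ gives a function $e$, vanishing to fourth order, with every $e-e_v$ smooth on $M$. Let $\chi$ be 1 on $[0,\frac12]$ and 0 on $[1,\infty)$, and for a small fixed $r_0$ put
\[
\hat\om=\om+\tfrac i2\pd\bar\pd\bigl[\chi(r/r_0)(f_t(r^2)-r^2)-\chi(r/t)e\bigr].
\]
Near $D$ this has a potential which is smooth apart from a multiple of $\log|z|$, for $z$ a holomorphic function defining $D$. So $\hat\om$ extends smoothly to $M$. Taylor expansion at scale $\rho$ shows that it satisfies (i) and (ii), and so is K\"ahler.

We claim that $\hat\om^3/\om^3-1=O(t^4\rho^{-3})$. For $r\le t$ this follows from (ii). For $r\ge t$, each term of $\hat\om^3-\om^3$ contains a factor $\hat\om-\om=O(t^4\rho^{-4})$. The terms cancel in the product model, and the error in that model is of relative size $O(\rho)$.

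Let $C^{k,1/2}_w$ be the H\"older space, at scale $\rho$, of functions of size $\rho^w$. On functions of mean zero, $\d^*\d:C^{2,1/2}_{-1}\to C^{0,1/2}_{-3}$ has an inverse bounded independently of $t$. For otherwise, Schauder estimates and rescaling at a maximum of $\rho|v|$ give a nonzero harmonic function bounded by $\rho^{-1}$ on $\C\times{\rm EH}_1$, or by $r^{-1}$ on $\C\times(\C^2\sm\{0\})$ or $X\sm F$. In the last two cases the singularity is removable. The function then vanishes, by Liouville's Theorem in the two noncompact cases, and because it has mean zero on $X$.

We solve $(\hat\om+i\pd\bar\pd v)^3=c\,\om^3$, where $c=1+O(t^4)$ is fixed by integration. The error is $O(t^4)$ in $C^{0,1/2}_{-3}$. On a ball of radius $Ct^4$ in $C^{2,1/2}_{-1}$ the nonlinear terms have Lipschitz constant $O(t)$. The Contraction Mapping Theorem and elliptic regularity give a solution with $i\pd\bar\pd v=O(t^4\rho^{-3})$, and this preserves (i) and (ii).
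\end{proof}

\subsection{Desingularizing SL 3-folds along circles}
\label{s62}

Let $\Pi=\{\ze_2=\bar\ze_1\}\subset\C^2$, oriented by $\ze_1$. Define $\Pi^\pm$ to be the closure in ${\rm EH}_t$ of
\[
\bigl\{\ze_1\ze_2\in(0,\infty),\quad f_t'(r^2)(|\ze_1|^2-|\ze_2|^2)=\pm t^2\bigr\}.
\]
The second function is the moment map of the action $(e^{i\phi}\ze_1,e^{-i\phi}\ze_2)$. In the Gibbons--Hawking description for this action, $\Pi^\pm$ lie over parallel rays starting at the two centres. So they are smooth SL planes with the phase of $\Pi$. For $r\ge t$ they are displaced from $\Pi/\{\pm1\}$ by $O(t^2/r)$.

In the coordinates $z=\ze_1^2$, $z'=\ze_2/\ze_1$ the plane $\Pi^+$ is tangent to $z'=\bar z/(2t^2)$. So it meets $\CP^1=\{z=0\}$ transversely in one point, with sign $+1$. Exchanging $\ze_1,\ze_2$ reverses the orientation of $\Pi$, so $\Pi^-$ meets $\CP^1$ with sign $-1$. Using $\U(2)$, we define $\Pi^\pm$ for every oriented Lagrangian plane $\Pi$ in $\C^2$.

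\begin{thm}\label{glue}
Let $\ti N\to X$ be a $\si$-equivariant SL immersion, such that the preimage of $F$ is the fixed set of $\si$, a union of oriented circles $\ga_j$. Suppose $N=\ti N/\si$ is a rational homology sphere, and choose signs $\varepsilon_j=\pm1$. Then for all small $t$ there is an SL immersion $N\to(M,\om_t)$. Its class $\de$ is independent of $t$, has the same image in $H_3(X/\si,\R)$ as $\ti N/\si$, and satisfies
\begin{equation}\label{intersect}
\de\cdot D_c=\textstyle\sum_j\varepsilon_j\,\ga_j\cdot c\quad\text{for all loops $c$ in $F$},
\end{equation}
for a fixed convention on orienting $D_c$.
\end{thm}

\begin{proof}
{\it Step 1.} At $b\in\ga_j$ the tangent space of $\ti N$ is $T_b\ga_j\oplus\Pi_b$, for an oriented Lagrangian plane $\Pi_b$ normal to $F$. Near $\ga_j$, $\ti N$ is displaced by $O(r^2)$ from the bundle of planes $\Pi_b$. Define an immersion $\hat N$ of $N$ in $M$ as follows. For $r\le t^{2/3}$ it is the bundle of planes $\Pi_b^{\varepsilon_j}$. For $r\ge2t^{2/3}$ it is $\ti N/\si$. In between, we interpolate the two displacements with a cut-off function.

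Then $\hat N$ meets $D$ transversely in one circle over each $\ga_j$, with sign $\varepsilon_j$. So its class has the stated properties. As $[\Om]$ is pulled back from $X/\si$, we may take the phase to be 1 and have $\int_{\hat N}\Im\Om=0$. Both $M$ and $\hat N$ have bounded geometry at scale $\rho$. By Proposition \ref{metric}, the restrictions of $\om_t$ and $\Im\Om$ to $\hat N$ are
\begin{equation}\label{error}
O(\rho)\ \text{ for }r\le2t^{2/3},\qquad O(t^4\rho^{-4})\ \text{ for }r\ge2t^{2/3}.
\end{equation}
Here we used that $t^2/r^2$ is comparable to $r$ in the interpolation region.

\smallskip
{\it Step 2.} We claim that for small $\tau>0$ the operator $a\mapsto(\d a,\d{*a})$, from 1-forms in $C^{1,1/2}_{\tau-1}$ to pairs of exact forms in $C^{0,1/2}_{\tau-2}$, has a right inverse bounded independently of $t$.

Transversely to $\ga_j$, the metric of $\hat N$ is a cone of angle $\pi$ smoothed at scale $t$. Doubling the polar angle, we identify $\hat N$ with $N$ so that its metric is uniformly equivalent to a fixed smooth metric $g_0$, with derivative bounds at scale $\rho$. Then $\rho$ is comparable to $t$ plus the distance to the circles. So for every ball $B_R$,
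\begin{equation}\label{morrey}
\textstyle\int_{B_R}\rho^{\tau-2}\le CR^{1+\tau}.
\end{equation}
Hodge theory for $g_0$ gives a primitive of an exact 2-form by means of a kernel bounded by $Cd^{-2}$, where $d$ is the distance. If the 2-form has norm one, then summing \eqref{morrey} over dyadic annuli outside the ball of radius $\rho$, and estimating directly inside it, bounds the primitive by $C\rho^{\tau-1}$. Schauder estimates bound it in $C^{1,1/2}_{\tau-1}$.

It remains to solve $\d^*\d v=h$ on $\hat N$, for $h$ of mean zero and norm one. By De Giorgi--Nash theory \cite{GrWi}, there are $C$ and $\tau_0\in(0,1)$, independent of $t$, such that the Green's function is bounded by $Cd^{-1}$ and has $\tau_0$-H\"older seminorm at most $Cd^{-1-\tau_0}$ at distance $d$ from its pole. Take $\tau<\tau_0$. Then \eqref{morrey} shows that $v$ oscillates by at most $CR^\tau$ on $B_R$. Schauder estimates at scale $\rho$ bound $\d v$ in $C^{1,1/2}_{\tau-1}$. This proves the claim.

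\smallskip
{\it Step 3.} Identify a 1-form $a$ with a normal vector field using $\om_t$, and let $\Psi(a)$ be the pull-back of $(\om_t,\Im\Om)$ under its exponential map. Both components are exact, since $H^2(N,\R)=0$ and $\int_{\hat N}\Im\Om=0$. By \eqref{error}, $\|\Psi(0)\|\le Ct^{2-2\tau/3}$.

By McLean's computation \cite{McLe} and \eqref{error}, $\d\Psi_0$ differs from the operator of Step 2, up to constant factors, by $O(t^{2/3})$. As $\rho\ge t$, the nonlinear part of $\Psi$ has Lipschitz constant at most $Ct^{\tau-2}R$ on the ball of radius $R\ll t^{2-\tau}$. For $R=Ct^{2-2\tau/3}$ this is $O(t^{\tau/3})$. The Contraction Mapping Theorem gives a zero of $\Psi$, with $\rho^{-1}|a|+|\na a|\le Ct^{\tau/3}$. It defines an SL immersion homotopic to $\hat N$, which is smooth by elliptic regularity.
\end{proof}

\subsection{Limits of SL currents as $t\to0$}

Let $t_i\to0$. We consider almost Calabi--Yau structures on $M$ whose $i^{\rm th}$ member is within $t_i^4$ of $(J,\om_{t_i},\Om)$ in $C^i$, and call them a {\it degenerating sequence}. They also satisfy the estimates of Proposition \ref{metric}.

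\begin{prop}\label{limit}
Let $U\subseteq X$ be open and $\si$-invariant. Let $T_i$ be SL currents of bounded volume in the corresponding open set of $M$, for a degenerating sequence. After passing to a subsequence, their lifts converge on $U\sm F$ to a $\si$-invariant SL current $T$ in $U$, and for each $x\in U$:
\begin{itemize}
\item[\rm(a)] If $x\notin\supp T$, then $T_i$ is zero over a fixed neighbourhood of $x$ for large $i$.
\item[\rm(b)] If $T$ is nonsingular at $x$, then $T_i$ is nonsingular over a fixed neighbourhood of $x$ for large $i$.
\end{itemize}
\end{prop}

\begin{proof}
The limit exists by compactness and Lemma \ref{remove}, and we may suppose $x\in F$. On $\C\times{\rm EH}_t$ we have $|\na\rho|^2=1-t^4\rho^{-4}$. The Hessian of $\rho^2$ is $J$-invariant, with eigenvalues $0$ and $2\pm2t^4\rho^{-4}$, each twice. So its trace on a Lagrangian 3-plane is 4. For $b_0\in F$ put $R^2=d_F(b,b_0)^2+\rho^2$. By Proposition \ref{metric}(ii), where $R$ is small,
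\[
\tr_{T_i}\na^2R^2\ge6-CR,\qquad|\na R|^2\le1+CR,\qquad\tr_{T_i}\na^2\rho\ge1/(2\rho).
\]
By the usual argument, the first two inequalities show that $e^{C'l}l^{-3}\|T_i\|\{R<l\}$ increases with $l$. The third gives
\begin{equation}\label{hardy}
\textstyle\int h^2\rho^{-1}\,\d\|T_i\|\le C\int|h||\na^{T_i}h|\,\d\|T_i\|
\end{equation}
for compactly supported $h$. So no volume concentrates on $F$ in this limit, or in any rescaled limit below.

Suppose $x_i\in\supp T_i$ converge to $x$. Let $r_i=\rho(x_i)$, and centre $R$ at the point of $F$ below $x_i$. As the geometry is bounded at scale $r_i$, we have $\|T_i\|\{R<2r_i\}\ge cr_i^3$. By monotonicity and \eqref{hardy}, $T$ has positive volume in every ball about $x$. This proves (a).

For (b), suppose $T_i$ is singular at $x_i$. Rescale by $r_i^{-1}$ and take a limit $T_\infty$. We show that it is nonsingular, which contradicts Allard's Theorem. If $r_i/t_i\to\infty$, then $T_\infty$ lifts to a nonzero SL current in $\C^3$. Its density at infinity is at most one by monotonicity, so it is a plane.

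Otherwise $T_\infty$ lies in $\C\times{\rm EH}_{t'}$ for some $t'>0$. By the same reasoning its blow-downs are quotients by $\si$ of planes $\R\times\Pi$, with multiplicity one. Let $z$ be the coordinate on $\C$. We claim that the harmonic functions $1,\Re z,\Im z$ are linearly dependent on $T_\infty$, and use a determinant argument as in \cite{Li}.

If not, the forms $I_l(h)=l^{-3}\int_{R<l}h^2\,\d\|T_\infty\|$ on their span are positive definite for large $l$, with $\det I_l\le Cl^4$. So $\det I_{2l}\le2^5\det I_l$ for a sequence $l\to\infty$. Choose a basis orthonormal for $I_l$ and orthogonal for $I_{2l}$. As $I_{2l}\ge I_l/8$, it is bounded for $I_{2l}$. After rescaling by $l^{-1}$, it converges to three $\si$-invariant harmonic functions on the ball of radius 2 in $\R\times\Pi$, less the axis. They have locally finite energy, so extend across the axis. By \eqref{hardy} they are orthonormal for $I_1$, and by Fatou's Lemma $\det I_2\le2^5$. But there is only one invariant harmonic polynomial in each of the degrees 0 and 1, so $\det I_2\ge2^{2(0+1+2)}$. This contradiction proves the claim.

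So a nonzero real linear function of $z$ is constant on $T_\infty$. Its Hamiltonian vector field is then tangent to $T_\infty$, and $T_\infty=\R\times\Si$ with $\Si$ special Lagrangian in ${\rm EH}_{t'}$. After hyperk\"ahler rotation, $\Si$ is a complex curve in a smooth affine quadric in $\C^3$. A blow-down of it is a line of multiplicity one in the quadric cone. So $\Si$ is a line, and is nonsingular.
\end{proof}

\section{The main result}
\label{s7}

\begin{thm}\label{main}
There exist a simply connected projective $3$-fold $(M,J)$ with a holomorphic volume form $\Om$, a primitive class $\de\in H_3(M,\Z)$, and Ricci-flat K\"ahler forms $\om_-,\om_+$ on $(M,J)$ with the following properties.
\begin{itemize}
\item[\rm(a)] For every almost Calabi--Yau structure near $(J,\om_-,\Om)$, there is no SL cycle in the class $\de$.
\item[\rm(b)] For every almost Calabi--Yau structure near $(J,\om_+,\Om)$, there is an immersed SL $3$-sphere in the class $\de$.
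\item[\rm(c)] For every almost Calabi--Yau structure near $(J,\om_+,\Om)$, an SL cycle in the class $\de$ with no handle has multiplicity one, and is either a smooth immersed submanifold, or is nonsingular except for one $T^2$-cone point.
\end{itemize}
\end{thm}

\begin{proof}
Take $s=s_+$, and apply Theorem \ref{glue} to the immersion of Proposition \ref{compact}(b). Choose $\varepsilon_3,\varepsilon_4$ so that the odd numbers $\varepsilon_3\ga_3\cdot\ka_3$ and $\varepsilon_4\ga_4\cdot\ka_3$ are both positive. For all small $t$ we get an immersed SL 3-sphere, in a class $\de$ which by \eqref{intersect} satisfies
\begin{equation}\label{nonzero}
\de\cdot D_{\ka_k}\ne0\qquad\text{for }k=1,2,3.
\end{equation}
The circle $\ga_1$ is nonseparating, and is the only one on its component of $F$. So $\de\cdot D_c=\pm1$ for some loop $c$, and $\de$ is primitive. By Theorem \ref{mclean}, (b) holds with $\om_+=\om_t$ for any small $t$.

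Now take $s=s_\pm$, and let $T_i$ be SL cycles in $\de$ for a degenerating sequence. Their volumes are bounded, so Proposition \ref{limit} gives a $\si$-invariant limit $T$ in $X$. As $F$ has real dimension two, every invariant class in $H^3(X,\R)$ is represented by an invariant form vanishing near $F$. Integrating such forms shows that $[T]=\de'$.

If $s=s_-$, then $T$ misses some $\ka_k$ by Proposition \ref{compact}(a). By Proposition \ref{limit}(a), $T_i$ misses $D_{\ka_k}$ for large $i$, which contradicts \eqref{nonzero}. So no such sequence exists, and (a) holds with $\om_-=\om_t$ for $s=s_-$ and any small $t$.

If $s=s_+$, then $T$ is tame by Proposition \ref{compact}(c). In case (1) of Definition \ref{tame}, $T$ has multiplicity one near the surface and the loop if these can be chosen in its nonsingular part, and then $T_i$ has a handle by Allard's Theorem. They can be so chosen. Indeed, in the proof of Proposition \ref{compact} they lie where $T$ is smoothly close to the model, together with one component of $O$ that meets this region, and the multiplicity is constant on that component. In case (2), Propositions \ref{stable} and \ref{limit} show that $T_i$ is nonsingular except for at most one $T^2$-cone point.

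In case (3), $T_i$ is nonsingular outside the preimage $U'\subset M$ of a small ball about the double point. We argue as in Proposition \ref{compact}, with $O=U'\cap(T_i)_{\rm reg}$. Either $T_i$ has a handle, or it is the sum in $U'$ of two SL currents converging to the two sheets. These are nonsingular by Proposition \ref{limit}(b), so $T_i$ is immersed with multiplicity one. Thus in every case $T_i$ satisfies the conclusion of (c) for large $i$. So (c) holds with $\om_+=\om_t$ for $s=s_+$ and any small $t$.
\end{proof}

\begin{cor}
Conjecture \ref{conj} is false. More generally, let $w$ be any real weight on SL cycles which is positive on immersed $3$-spheres in primitive classes. Suppose either that $w\ge0$, or that $w$ is zero on cycles with a handle and nonnegative on the two kinds of cycle in Theorem \ref{main}{\rm(c)}. Then the weighted count of SL cycles in $\de$ is zero on one nonempty open set of K\"ahler forms on $(M,J)$, and positive or infinite on another. Both sets contain Ricci-flat forms, and the same holds for all small deformations of $J$.
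\end{cor}

\begin{proof}
Near $\om_-$ the sum is empty. Near $\om_+$ all its terms are nonnegative, and one is positive. As $h^{2,0}(M)=0$, the Ricci-flat forms $\om_\pm$ deform with $J$.
\end{proof}

We finish with some comments, which we do not claim to prove. In Theorem \ref{large}(b) the convex set $\{p_*\}\times Q$ is a holomorphic disc with one corner, at the double point. We expect that as $s$ decreases this `teardrop' shrinks to a point, and that the sphere ends at a singularity whose tangent cone is two planes meeting in a line. This would be a degeneration of index one that is not an isolated conical singularity, and so is not covered by \cite{Joyc4,Joyc5}. Shrinking teardrops appear in a similar way in Joyce's picture of Lagrangian mean curvature flow \cite{Joyc6}.

For the same reason we expect our sphere to have obstructed Floer cohomology. Theorem \ref{main} does not decide whether a count of only embedded or unobstructed spheres can be invariant, and it does not conflict with the conjectures of \cite{Joyc6}. It does show that an invariant count which includes all immersed spheres needs signs. By analogy with Welschinger's count of real curves \cite{Wels}, a natural weight to try is $(-1)^{d(N)}|H_1(N,\Z)|$, where $d(N)$ is the number of double points.

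\end{document}
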